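\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\def\R{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\K{\mathbf{C}}
\def\Ha{\mathcal{H}}
\def\M{\mathcal{M}}
\def\mass{\mathbf{M}}
\def\e{\varepsilon}
\def\wt{\widetilde}
\newcommand{\ch}[1]{[\![#1]\!]}

\title[The M\"obius cone and the unoriented Plateau problem]
{The M\"obius cone and boundary singularities in the unoriented Plateau problem}
\author{Claude}
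\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary behaviour of hypersurfaces of least area when no orientation is prescribed. We prove that the cone over Lawson's minimal M\"obius band, a hypersurface of $\R^4$ bounded by a plane, minimizes area mod 2. We then show, for every $n\ge3$, that an $n$-dimensional minimizer with $C^{1,\alpha}$ boundary which is weakly close to the product of this cone with $\R^{n-3}$ is singular exactly along an $(n-3)$-dimensional $C^{1,\beta}$ submanifold of its boundary. At each singular point its unique tangent cone is a copy of that product. Such singular sets have the largest possible dimension. They occur for some smooth graphs over the boundary of a smooth domain, and for all boundaries near these.
\end{abstract}

\maketitle

\section{Introduction}

Given a closed embedded $(n-1)$-dimensional submanifold $\Gamma$ of $\R^{n+1}$, the Plateau problem asks for a hypersurface $T$ of least mass $\mass(T)$ subject to
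\[\partial T=\ch{\Gamma}.\]
We always assume that $\Gamma$ is of class $C^{1,\alpha}$, with $0<\alpha<1$. The competitors may be integral currents, in which case $\Gamma$ has to be oriented, or flat chains mod 2 \cite{Fle}, in which case orientation plays no role. Away from $\Gamma$ the two problems have the same regularity theory, and the singular set has dimension at most $n-7$ \cite{Fed}.

For integral currents, Hardt and Simon \cite{HS} proved that there are no singularities on $\Gamma$, whatever its curvature. Bourni \cite{Bou1} proved the counterpart for the Dirichlet problem. There $\Gamma$ is the graph of a $C^{1,\alpha}$ function over the boundary of a $C^{1,\alpha}$ domain $\Omega\subset\R^n$, and the competitors are confined to $\overline\Omega\times\R$. The minimizer, even with prescribed mean curvature, is then a $C^{1,\alpha}$ manifold-with-boundary. For recent work in these directions see \cite{DDF,NR}, and for soap films see \cite{DG}. Both theorems depend on the flatness of the tangent cones at boundary points. In \cite{HS} flatness comes from the orientation. In \cite[Appendix B]{Bou1} it comes from the obstacle, which puts the cone in a halfspace, where a lemma of Allard \cite{All2} applies.

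With neither an orientation nor an obstacle, some tangent cones must fail to be flat. Indeed, a projective plane embedded in $\R^4$ bounds no compact $3$-manifold, so a minimizer that spans it has a singular boundary point. This argument gives no information on the shape of the singularity. To our knowledge no singular hypercone with linear boundary had been shown to minimize area mod 2, and no description of a minimizer near such a point was available.

In this paper we identify such a cone and develop the regularity theory around it. The cone is
\[\K_0=\{(z,w)\in\CC^2: z\bar w=|z|w\}.\]
Its boundary is the plane $\{z=0\}$. Its link is an embedded minimal M\"obius band in $S^3$, one half of Lawson's Klein bottle $\tau_{1,2}$ \cite{Laws}. Our Main Theorem (Theorem \ref{main}) has two parts. The first is that $\K=\K_0\times\R^{n-3}$ minimizes area mod 2. The second is that any minimizer which is close to $\K$ in $L^2$ is singular precisely along an $(n-3)$-dimensional $C^{1,\beta}$ submanifold of $\Gamma$, and converges to a copy of $\K$ at a power rate at each point of this submanifold. In particular the singularity is stable: a small change of $\Gamma$ can neither remove it nor split it.

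The boundary singular set never has dimension greater than $n-3$ (Lemma \ref{dimension}). We show in Theorem \ref{examples} that this dimension is attained, by singularities modelled on $\K$, for an open set of boundaries which includes smooth graphs over $\partial\Omega$. These are the boundary data of \cite{Bou1}. They bound smooth oriented hypersurfaces, so the singularities are not forced by the topology of $\Gamma$. We do not prove that $\K_0$ is the only singular minimizing cone in $\R^4$ bounded by a plane, and we leave that question open.

Since $\K_0$ is not orientable, it cannot be calibrated. We use instead the circles $\{|z|=a,\ w=q+pz\}$. Each of them links the boundary once, almost all of them meet $\K_0$ exactly once, and they satisfy an exact Crofton formula in every cylinder $\{|z|=a\}$. This proves minimality, with a remainder term that controls one component of the unit normal of the competitor. The remainder in turn prevents the $L^2$ distance to $\K$ from concentrating at the axis of $\K$, so that a blow-up argument can be carried out.

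Several ingredients come from earlier work. Crofton's formula is the classical way to show that projective subspaces minimize mod 2 \cite{Ber}, and slicing was developed as a method for proving minimality by Lawlor \cite{Lawl}. The slices of $\K_0$ are one-sided quotients of the helicoid, which appear in Ros's study of stable and least area surfaces in quotients of $\R^3$ \cite{Ros}. The blow-up scheme and the vector field used in Lemma \ref{tilt} follow Simon \cite{Sim2}. Simon's argument needs points of density at least that of the cone along the whole axis. We do not know in advance that such points exist, and the Crofton remainder replaces this hypothesis. M\"obius bands also produce boundary singularities in mean curvature flow \cite{Whi}. Finally, the observation about the projective plane and the choice of Lawson's band as a candidate are not ours. We recall them from White and from work of Bernstein and Ketover on this band, although we cannot give a precise reference. For the same reason we claim no novelty for the eigenvalue count in Appendix \ref{appA}.

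\section{The M\"obius cone}

\subsection*{Notation and Definitions}

Let $n\ge3$. We write the points of $\R^{n+1}=\CC\times\CC\times\R^{n-3}$ as $X=(z,w,y)$ and set
\[x=(z,w),\quad a=|z|,\quad r=|x|,\quad L=\{z=0\},\quad S=\{x=0\}.\]
We call $S$ the axis. The letters $z$ and $x$ also denote the vector fields $(z,0,0)$ and $(z,w,0)$. If $n=3$ the variable $y$ is absent, and cut-off functions of $y$ are equal to $1$. We write $B_\rho(X)$ for an open ball and $B_\rho=B_\rho(0)$. Constants $c$ depend only on $n$ and $\alpha$ unless we indicate otherwise.

A \emph{chain} is a locally rectifiable flat chain mod 2. An $n$-chain has the form $T=\ch{M}$ for a rectifiable set $M$, its mass is $\Ha^n(M)$, and addition corresponds to symmetric difference. We call $T$ \emph{minimizing} in an open set $W$ if, for each $W'\Subset W$, its mass in $W'$ cannot be lowered by adding a cycle compactly supported in $W'$. For minimizing $T$ we take $M=\spt T$. A point of $M$ is \emph{regular} if near it $M$ is a $C^{1,\alpha}$ hypersurface whose boundary, possibly empty, is $\Gamma$. The remaining points form $\sing T$. The standard facts that we need are collected in Appendix \ref{appB}.

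Integrals over $M$ are taken with respect to $\Ha^n$, and $\nabla$ and $\dvg$ are the tangential gradient and divergence. The unit normal $\nu$ is defined up to sign. We denote its $y$-component by $\nu_y$ and put $\nu_a=\nu\cdot z/a$.

\begin{definition}
The M\"obius cone is $\K=\K_0\times\R^{n-3}$, where
\[\K_0=\{z\bar w=|z|w\}=\{(ae^{2is},be^{is}):a\ge0,\ b,s\in\R\}.\]
We let $d(X)=\dist(X,\K)$.
\end{definition}

The link $\Sigma=\K_0\cap S^3$ is parametrized by
\begin{equation}\label{param}
F(s,t)=(\sin t\,e^{2is},\ \cos t\,e^{is}),\qquad 0\le t\le\pi,\qquad (s,t)\sim(s+\pi,\pi-t).
\end{equation}
It is a smooth embedded M\"obius band bounded by the great circle $\{z=0\}$. Hence $\K\setminus S$ is a smooth hypersurface with boundary $L\setminus S$, and $\partial\ch{\K}=\ch{L}$. The same formula with $t<0$ continues $\Sigma$ across its boundary as a minimal surface (Appendix \ref{appA}). The fields $z$ and $x$ are tangent to $\K$, so
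\begin{equation}\label{tangent}
\nu_a=0,\qquad \nu_y=0,\qquad x\cdot\nu=0\qquad\text{on }\K\setminus L.
\end{equation}

\subsection*{A Crofton formula}

For $a>0$ and $p,q\in\CC$ let
\[N_a=\{(z,w)\in\CC^2:|z|=a\},\qquad \gamma_{a,p,q}=\{(z,q+pz):|z|=a\}\subset N_a.\]

\begin{lemma}\label{crofton}
\emph{(i)} For every countably $2$-rectifiable Borel set $\Lambda\subset N_a$,
\[\Ha^2(\Lambda)=\frac1\pi\int_\CC\int_\CC\#(\Lambda\cap\gamma_{a,p,q})\,dq\,\frac{dp}{(1+|p|^2)^2},\]
where $dp$ and $dq$ denote Lebesgue measure.

\emph{(ii)} If $q\ne a\bar p$, then $\gamma_{a,p,q}$ meets $\K_0$ in exactly one point.
\end{lemma}

\begin{proof}
For fixed $p$, the circles are the fibres of the map $(z,w)\mapsto w-pz$ on $N_a$. Identify the tangent space of $N_a$ with $\R\times\CC$ by means of the unit vector $(iz/a,0)$ and the $w$-plane. The differential of the map becomes $(\tau,v)\mapsto v-\tau\xi$, where $\xi=ipz/a$. Its Jacobian on a plane with unit normal $\nu$ is $|\nu\cdot(1,\xi)|$. By the area formula,
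\[\int_\CC\#(\Lambda\cap\gamma_{a,p,q})\,dq=\int_\Lambda|\nu\cdot(1,\xi)|\,d\Ha^2.\]
At each point of $\Lambda$ the map $p\mapsto\xi$ is a rotation. Moreover $\xi\mapsto(1,\xi)/\sqrt{1+|\xi|^2}$ parametrizes a hemisphere $S^2_+$ with Jacobian $(1+|\xi|^2)^{-3/2}$. Therefore
\[\int_\CC\frac{|\nu\cdot(1,\xi)|}{(1+|p|^2)^2}\,dp=\int_{S^2_+}|\nu\cdot\omega|\,d\Ha^2(\omega)=\pi,\]
and (i) follows from Fubini's theorem.

For (ii), put $w=q+pz$ and $|z|=a$ in the equation $z\bar w=aw$. It becomes
\[z\,\overline{(q-a\bar p)}=a\,(q-a\bar p).\]
This has exactly one solution $z$, and the solution has modulus $a$.
\end{proof}

\subsection*{The cone is minimizing}

\begin{theorem}\label{minimal}
Let $D\subset\R^{n-3}$ be an open ball. Let $T=\ch{M}$ be a chain in $\CC^2\times D$ with $\partial T=\ch{L}$ that coincides with $\ch{\K}$ on $\{r>R\}$. Then, for every non-negative $\psi\in C_c(D)$,
\begin{equation}\label{deficit}
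\frac12\int_{M\cap\{r\le R\}}\psi(y)\,\nu_a^2\le\int_{M\cap\{r\le R\}}\psi(y)-\int_{\K\cap\{r\le R\}}\psi(y).
\end{equation}
In particular $\ch{\K}$ is minimizing in $\R^{n+1}$. Adding a non-zero compactly supported cycle strictly increases its mass.
\end{theorem}

\begin{proof}
The cycle $T+\ch{\K}$ is the boundary of a set $U$ of locally finite perimeter in $\CC^2\times D$. Since $\{r>R\}$ is connected, we can take $U\subset W=\{r\le R\}$. We may then assume that $M=\K\mathbin{\triangle}\partial^*U$.

Fix $p$. The functions $(\arg z,\,a,\,w-pz,\,y)$ are smooth coordinates on the complement of $L$, and the circles $\gamma=\gamma_{a,p,q}\times\{y\}$ are coordinate curves. For almost every $(a,q,y)$, the restriction of $\chi_U$ to $\gamma$ has bounded variation and its jump set is $\gamma\cap\partial^*U$ \cite[Theorem 3.108]{AFP}. This set therefore has an even number of points. By Lemma \ref{crofton}(ii), $\#(M\cap\gamma)$ is odd, so it is at least $1=\#(\K\cap\gamma)$. Since $M$ and $\K$ agree outside $W$,
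\[\#(M\cap W\cap\gamma)\ge\#(\K\cap W\cap\gamma).\]
We integrate in $p$ and $q$. By Lemma \ref{crofton}(i), for almost every $(a,y)$,
\[\Ha^2\big(M\cap W\cap(N_a\times\{y\})\big)\ge\Ha^2\big(\K\cap W\cap(N_a\times\{y\})\big).\]
The gradients of the functions $a,y_1,\dots,y_{n-3}$ are orthonormal. Hence the map $(a,y)$ has Jacobian $(1-\nu_a^2-|\nu_y|^2)^{1/2}$ on a hypersurface. This is at most $1-\nu_a^2/2$ on $M$, and it equals $1$ on $\K$ by \eqref{tangent}. The coarea formula now gives \eqref{deficit}.

If $T+\ch{\K}$ has compact support, then $U$ is bounded, and we obtain minimality by taking $\psi=1$ on the projection of $\overline U$. If the masses are equal, then $\nu_a=0$ almost everywhere on $M$, and hence on $\partial^*U\subset M\cup\K$. The divergence theorem for the field $z$ gives $2|U|=0$.
\end{proof}

\begin{rmk}
The comparison uses only that $M$ meets almost every circle $\gamma$. Hence $\K$ also has least area, under compact changes, among rectifiable sets that meet every loop linking $L$ once. This is the spanning condition of \cite{HP}.
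\end{rmk}

\begin{rmk}
The density of $\K$ at the origin is $\frac14\int_0^\pi(1+3\sin^2t)^{1/2}\,dt$, which is at most $\frac\pi4\sqrt{5/2}<\frac32$. For integral currents, boundary points of density less than $3/2$ are regular even under prescribed mean curvature \cite{DS}. That criterion therefore fails mod 2.
\end{rmk}

\section{Minimizers close to the cone}

\begin{definition}\label{class}
For $\kappa>0$, the class $\M_\kappa$ consists of the minimizing chains $T=\ch{M}$ in $B_{10}$ whose boundary there is $\Gamma=\{z=\varphi(w,y)\}$, where $\varphi:L\cap B_{10}\to\CC$ satisfies
\[\varphi(0)=0,\qquad D\varphi(0)=0,\qquad [D\varphi]_\alpha\le\kappa.\]
The \emph{excess} of $T\in\M_\kappa$ is
\[E=\Big(\int_{M\cap B_{10}}d^2+\kappa\Big)^{1/2}.\]
\end{definition}

In this section $T\in\M_\kappa$ and $E$ is sufficiently small. Note that $\kappa\le E^2$.

We flatten the boundary with the map $\Psi(z,w,y)=(z-\varphi(w,y),w,y)$, and we let $\wt M=\Psi(M)\cap B_9$. Then $\ch{\wt M}$ has boundary $\ch{L}$ in $B_9$, it satisfies the mass bounds of Lemma \ref{standard}(i), and $\int_{\wt M}d^2\le cE^2$.

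Let $Y$ be a Lipschitz vector field with compact support in $B_9$ which is $C^1$ away from $L$ and tangent to $L$ along $L$. Then
\begin{equation}\label{firstvar}
\Big|\int_{\wt M}\dvg Y\Big|\le c\kappa\Lip Y.
\end{equation}
To see this, apply Lemma \ref{standard}(ii) to $Y\circ\Psi$. The component of this field normal to $\Gamma$ is at most $c\kappa\sup|Y|$. Changing variables costs at most $c\kappa\Lip Y$, because $|D\Psi-I|\le c\kappa$.

\subsection*{Graphical representation away from the axis}

Fix $\sigma\in(0,1/100)$ with the following property. For $P\in\K\setminus S$ and $\rho=\sigma r(P)$, the set $(\K\setminus L)\cap B_{2\rho}(P)$ is connected and lies in an almost flat embedded piece of the smooth continuation of $\K$. For a section $u$ of the normal bundle of $\K$, we write $\graph u=\{X+u(X)\}$.

\begin{lemma}\label{local}
There is $\e_0>0$ with the following property. Let $P\in(\K\setminus S)\cap B_8$, let $\rho=\sigma r(P)$, and set
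\[E_P^2=\rho^{-n-2}\int_{\wt M\cap B_{2\rho}(P)}d^2.\]
If $E_P+\kappa\le\e_0$, then in $B_\rho(P)$ the set $\wt M$ is either empty or equal to $\graph u$, where $u$ is of class $C^{1,\alpha}$, vanishes on $L$, and satisfies
\[\rho^{-1}|u|+|\nabla u|\le c(E_P+\kappa).\]
\end{lemma}

\begin{proof}
Translate $T$ so that $\Psi(P)=P$, and rescale so that $\rho=1$. On $B_2(P)$ the map $\Psi$ is then within $c\kappa$ of the identity in $C^{1,\alpha}$. Up to translations along $S$, the point $P$ ranges over a compact set.

Consider a sequence with $E_P+\kappa\to0$. By Lemma \ref{standard}(iii), a subsequence converges in $B_2(P)$ to a chain with support in $\K$ and boundary $\ch{L}$. By the constancy theorem the limit is $0$ or $\ch{\K}$. In the first case the supports eventually miss $B_{3/2}(P)$.

In the second case the masses converge to that of a smooth hypersurface-with-boundary of multiplicity one, so Lemma \ref{standard}(iv) applies. Thus, for small $\e_0$, the set $M\cap B_{3/2}(P)$ is a normal graph over a $C^{1,\alpha}$ domain in the continuation of $\K$. The graph function is small in $C^1$ and bounded in $C^{1,\alpha}$. Both hypersurfaces are minimal, so this function solves a linear homogeneous elliptic equation in divergence form, with coefficients bounded in $C^{0,\alpha}$. Its $L^2$ norm is at most $c(E_P+\kappa)$. Its boundary values, which describe $\Gamma$, have $C^{1,\alpha}$ norm at most $c\kappa$. The local estimates in \cite[Sections 8.6, 8.10, 8.11]{GT} bound its $C^{1,\alpha}$ norm in a smaller ball by $c(E_P+\kappa)$. Applying $\Psi$ gives the lemma.
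\end{proof}

\begin{cor}\label{global}
\emph{(i)} Let $\delta\in(0,1]$. If $E\le\e(\delta)$, then in $B_7\cap\{r>\delta\}$ we have $\wt M=\graph u$, where $u\in C^{1,\alpha}$ vanishes on $L$ and $|u|+|\nabla u|\le c(\delta)E$.

\emph{(ii)} $\displaystyle\int_{\wt M\cap B_7}(x\cdot\nu)^2\le cE^2$.
\end{cor}

\begin{proof}
By the lower mass bound, $\sup_{\wt M\cap B_8}d\to0$ as $E\to0$. We apply Lemma \ref{local} at every point of the connected set $\K\cap B_8\cap\{r>\delta/2\}$. The empty alternative cannot hold at points of $L$, so it holds nowhere. This proves (i).

On the set $\{d\ge\sigma r/4\}$ we have $(x\cdot\nu)^2\le r^2\le cd^2$. We cover the rest of $B_7$ by balls $B_\rho(P)$ as in Lemma \ref{local} whose doubles have bounded overlap. In each of them
\[\int_{\wt M\cap B_\rho(P)}(x\cdot\nu)^2\le c\rho^{n+2}(E_P^2+\kappa^2).\]
If $E_P+\kappa>\e_0$, this follows from the upper mass bound. Otherwise it follows from Lemma \ref{local}, since $|x\cdot\nu|\le c(|u|+\rho|\nabla u|)$ on $\graph u$ by \eqref{tangent}. Summing over the balls and using $\sum\rho^{n+1}\le c$ gives (ii).
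\end{proof}

\subsection*{Estimates near the axis}

Close to $S$ we have no graphical description, and the topology of $\wt M$ is not yet controlled. The next two estimates nevertheless hold across $S$.

\begin{lemma}\label{tilt}
$\displaystyle\int_{\wt M\cap B_3}\nu_a^2\le cE^2$.
\end{lemma}

\begin{proof}
We work in $\{|y|<4\}$. Let $u$ be given by Corollary \ref{global}(i) with $\delta=1$. Let $\chi(r)$ be a smooth function equal to $1$ for $r\le13/3$ and to $0$ for $r\ge14/3$. Define $M'$ to be $\wt M$ in $\{r<4\}$ and $\graph(\chi u)$ in $\{r>2\}$. Then $\partial\ch{M'}=\ch{L}$, and $M'=\K$ in $\{r\ge5\}$.

Let $\psi(y)$ be a smooth cut-off function with compact support in $\{|y|<4\}$ and equal to $1$ for $|y|\le3$. Let $\zeta(r)$ be a smooth cut-off function equal to $1$ for $r\le5$, and put $Y=\psi^2\zeta\,x$. We claim that
\begin{equation*}
\Big|\int_{M'}\dvg Y\Big|\le cE^2.\tag{1}
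\end{equation*}
Using a partition of unity in $r$, write $Y=Y_1+Y_2$, with $Y_1$ supported in $\{r<4\}$ and $Y_2$ in $\{r>3\}$. Both fields are tangent to $\K$ and to $L$. The contribution of $Y_1$ is at most $c\kappa$ by \eqref{firstvar}.

For $Y_2$, consider $I(v)=\int_{\graph v}\dvg Y_2$, where $v$ vanishes on $L$. This is the integral over $\K$ of a smooth function of $(X,v,\nabla v)$. If $v$ is smooth, the first variation formula gives
\[I(tv)=-\int_{\graph(tv)}\vec H\cdot Y_2,\]
with no boundary term because $Y_2$ is tangent to $L$. Both $\vec H$ and the normal component of $Y_2$ are $O(t)$. Hence the constant and linear terms in the Taylor expansion of $I$ vanish, for smooth $v$ and by approximation for $v\in C^1$. It follows that $|I(\chi u)|\le c\|\chi u\|_{C^1}^2\le cE^2$, which proves (1).

In $\{r\le5\}$ we have
\[\dvg Y=\psi^2(3+|\nu_y|^2)-2\psi\,(x\cdot\nu)(\nu_y\cdot D\psi)\ge3\psi^2-(x\cdot\nu)^2|D\psi|^2\]
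on $M'$, and $\dvg Y=3\psi^2$ on $\K$. We subtract the identity $\int_\K\dvg Y=0$ from (1). Corollary \ref{global} then gives
\[\int_{M'\cap\{r\le5\}}\psi^2-\int_{\K\cap\{r\le5\}}\psi^2\le cE^2.\]
The lemma follows from \eqref{deficit}, applied to $M'$.
\end{proof}

\begin{lemma}\label{nonconc}
$\displaystyle\int_{\wt M\cap B_2}\Big(\frac1{r^{1/2}}+\frac{1-a/r}{r}\Big)d^2\le cE^2$.
\end{lemma}

\begin{proof}
For $z=ae^{i\vartheta}\ne0$ let
\[f=|\operatorname{Im}(we^{-i\vartheta/2})|=\frac{|aw-z\bar w|}{2a}.\]
This is the distance to $\K$ within the $w$-plane, so $d\le f\le r$. The function $f^2$ is smooth away from $L$. The first expression for $f$ gives $z\cdot Df^2=0$ and $a|Df^2|\le2rf$. The second gives $af\le crd$, because $aw-z\bar w$ vanishes on $\K$ and has gradient at most $cr$.

Let $\eta\in C_c^\infty(B_3)$ be non-negative and equal to $1$ on $B_2$. For $\tau\in[0,1]$ the field $Y=\eta^2r^{-\tau}f^2z$ is Lipschitz and vanishes on $L$. On $\wt M$ we have
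\[\dvg z\ge1,\qquad |z\cdot\nabla r|\le a,\qquad |z\cdot\nabla f^2|=|z\cdot\nu|\,|\nu\cdot Df^2|\le2rf|\nu_a|,\]
and also $f|z\cdot\nabla\eta|\le crd$. So \eqref{firstvar} gives
\begin{equation*}
\int_{\wt M}\eta^2r^{-\tau}\Big(1-\frac{\tau a}r\Big)f^2\le c\int_{\wt M}\eta f\,(|\nu_a|+d)+c\kappa.\tag{1}
\end{equation*}
For $\tau=0$, Young's inequality and Lemma \ref{tilt} yield $\int_{\wt M}\eta^2f^2\le cE^2$. The right-hand side of (1) is therefore at most $cE^2$. We now take $\tau=1/2$ and $\tau=1$ in (1) and use $d\le f$.
\end{proof}

\subsection*{Jacobi fields}

\begin{lemma}\label{linear}
There is $\mu\in(0,1/2)$ with the following property. Let $v$ be a Jacobi field on $(\K\setminus S)\cap B_2$ that vanishes on $L$ and satisfies
\[\int_{\K\cap B_2}\Big(1+\frac{1-a/r}r\Big)|v|^2\le1.\]
Then there is a Killing field $Y$ of $\R^{n+1}$, tangent to $L$ and bounded by $c$ on $B_1$, such that
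\[\int_{\K\cap B_\rho}|v-Y^\perp|^2\le c\rho^{n+2+2\mu}\qquad\text{for }0<\rho\le1/2.\]
\end{lemma}

\begin{proof}
Expand $v(r\omega,y)=\sum_iv_i(r,y)\phi_i(\omega)$ in the orthonormal eigensections of Lemma \ref{spectrum}. We regard $v_i$ as a function on the ball $B_2\subset\R^3\times\R^{n-3}$ that is radial in the first factor. Then $\sum_i\int_{B_2}v_i^2\le c$, and
\[\Delta v_i=\lambda_ir^{-2}v_i\qquad\text{for }r>0.\]

\textit{Case 1: $i\ge4$.} Since $\lambda_4>2$, we can choose $\mu\in(0,1/2)$ so that $m=3/2+\mu$ satisfies $m^2<\lambda_4+1/4$. Testing the equation with $\eta^2v_i$ and using Hardy's inequality in $\R^3$, we get
\begin{equation*}
\int|D_y(\eta v_i)|^2+\Big(\lambda_4+\frac14\Big)\int\frac{\eta^2v_i^2}{r^2}\le\int v_i^2|D\eta|^2\tag{1}
\end{equation*}
for Lipschitz $\eta\ge0$ with compact support in $B_2\setminus\{r=0\}$. Applying this to $(\eta-t)_+$ and letting $t\to0$, we see that (1) holds whenever $\eta$ has compact support in $B_2$ and vanishes on $\{r=0\}$.

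Take $\eta=\psi^3k$, where $\psi$ is a cut-off function and $k=\min\{r^{-m},\e^{-2m}r^m\}$. For any $\delta>0$,
\[|D\eta|^2\le(m^2+\delta)\frac{\eta^2}{r^2}+c(\delta)\psi^4k^2\le(m^2+2\delta)\frac{\eta^2}{r^2}+c'(\delta).\]
The second inequality is clear where $c(\delta)r^2\le\delta\psi^2$. Elsewhere $\psi^4k^2$ is at most a multiple of $r^{4-2m}$, which is bounded. We fix $\delta$ small, absorb the first term in (1), and let $\e\to0$. On any smaller ball $B'\Subset B_2$ this gives
\[\int_{B'}\big(r^{-5-2\mu}v_i^2+|D_yv_i|^2\big)\le c(B')\int_{B_2}v_i^2.\]
The $y$-derivatives of $v_i$ solve the same equation, so by induction they satisfy the same bound. Sobolev's inequality in $y$ then bounds $\int_{\{r<1/2\}}r^{-5-2\mu}v_i^2(\cdot,y)$ uniformly for $|y|\le1/2$. The constants do not depend on $i$, and so
\[\sum_{i\ge4}\int_{B_\rho}v_i^2\le c\rho^{n+2+2\mu}.\]

\textit{Case 2: $i=3$.} Here $\lambda_3=2$. Thus $v_3/r$, regarded as a function on $\R^5\times\R^{n-3}$, is square integrable and harmonic away from a subspace of codimension $5$. Cutting off a test function at distance $\e$ from this subspace produces an error of order at most $\e^{-2}\e^{5/2}$. So the singularity is removable, and $v_3=c_3r+O(|X|^2)$.

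\textit{Case 3: $i=1,2$.} By the first two cases, $r^{-1}|\sum_{i\ge3}v_i\phi_i|^2$ is integrable on $\K\cap B_1$. By hypothesis, the same is then true of $r^{-1}(1-a/r)|v_1\phi_1+v_2\phi_2|^2$. The function $1-a/r$ is positive almost everywhere on $\Sigma$, so it defines a positive definite form on the span of $\phi_1$ and $\phi_2$. Hence $\int_{B_1}r^{-1}v_i^2<\infty$, and
\[\e^{-2}\int_{B_1\cap\{r<\e\}}|v_i|\le c\Big(\int_{B_1\cap\{r<\e\}}r^{-1}v_i^2\Big)^{1/2}\longrightarrow0.\]
As $\lambda_i=0$, it follows that $v_i$ is harmonic in all of $B_1$. It is radial in $\R^3$, so $v_i=c_i+b_i\cdot y+O(|X|^2)$.

In Cases 2 and 3 the coefficients and the error terms are controlled by the $L^2$ norms. By Lemma \ref{spectrum}, $r\phi_3$ is a multiple of $(iz,0,0)^\perp$. Likewise $\phi_1$ and $\phi_2$ are multiples of $e_1^\perp$ and $e_2^\perp$, where $e_1,e_2$ is the standard basis of the $w$-plane. Finally, $(c_i+b_i\cdot y)e_i^\perp$ is the normal part of the Killing field
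\[(c_i+b_i\cdot y)e_i-(X\cdot e_i)(0,0,b_i).\]
All of these fields are tangent to $L$, and a linear combination of them gives $Y$.
\end{proof}

\subsection*{Decay of the excess}

For a rigid motion $g$ we write $|g-\id|=\sup_{B_1}|g(X)-X|$.

\begin{lemma}\label{improve}
There is $c_0$ with the following property. If $\theta\in(0,1/100)$ and $E\le\e(\theta)$, then there is a rigid motion $g$ with $g(L)=L$, $|g-\id|\le c_0E$ and
\[\int_{M\cap B_{20\theta}}\dist(X,g\K)^2\le c_0\theta^{n+2+2\mu}E^2.\]
\end{lemma}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence $T_j\in\M_{\kappa_j}$ with $E_j\to0$. Let $u_j$ be given by Corollary \ref{global}(i). A subsequence of $u_j/E_j$ converges locally uniformly on $(\K\setminus S)\cap B_6$ to a locally Lipschitz section $v$ that vanishes on $L$.

Away from $L$, the hypersurface $M_j$ is a minimal graph over $\K$. Its graph function differs from $u_j$ by $O(\kappa_j)=o(E_j)$. Hence $v$ is a Jacobi field, and by boundary regularity it is smooth up to $L\setminus S$. By Lemma \ref{nonconc}, a fixed multiple of $v$ satisfies the hypothesis of Lemma \ref{linear}. Let $Y$ be the Killing field that this lemma associates with $v$, and let $g_j$ be its flow at time $E_j$.

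On compact sets away from $S$, the cone $g_j\K$ is the graph of $E_jY^\perp+o(E_j)$. So for each $\delta>0$,
\[\limsup_jE_j^{-2}\int_{\wt M_j\cap B_{21\theta}\cap\{r>\delta\}}\dist(X,g_j\K)^2\le\int_{\K\cap B_{21\theta}}|v-Y^\perp|^2\le c\theta^{n+2+2\mu}.\]
On $\{r\le\delta\}$ we use $\dist(X,g_j\K)\le d+cE_j$. By Lemma \ref{nonconc} and the upper mass bound, this region contributes at most $c(\delta^{1/2}+\delta^3)$, which tends to $0$ with $\delta$. Finally, passing from $\wt M_j$ to $M_j$ moves points by $o(E_j)$.
\end{proof}

\begin{cor}\label{step}
There are $\theta\in(0,1/100)$ and $\e>0$, with $\theta^\alpha\le1/4$, such that the following holds when $E\le\e$. Let $\Pi=\{y=\Lambda x\}$, where $\Lambda$ is linear and $|\Lambda|\le1$. Then there is a rigid motion $h$ with
\[h(0)\in\Gamma\cap\Pi,\qquad|h-\id|\le cE,\]
such that $(\theta^{-1}h^{-1})_\#T$ belongs to $\M_{2\theta^\alpha\kappa}$ and has excess at most $E/2$.
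\end{cor}

\begin{proof}
Let $g$ be given by Lemma \ref{improve}. Then $gS=\{z=0,\ w=\ell(y)\}$, where $\ell$ is affine with coefficients at most $cE$. By the contraction principle, $\Pi$ contains a point
\[Z=(\varphi(\ell(y),y),\ \ell(y),\ y)\in\Gamma\]
with $|Z|\le cE$. Its distance from $gS$ is at most $c\kappa$. Let $R$ be a rotation that takes $L$ to $T_Z\Gamma$ and satisfies $|R-I|\le c\kappa$, and put $h(X)=Z+R(g(X)-g(0))$.

In $B_1$ the cones $h\K$ and $g\K$ are within $c\kappa$ of each other. If $\e$ is small in terms of $\theta$, the rescaled chain lies in $\M_{2\theta^\alpha\kappa}$, and the square of its excess is at most
\[c\theta^{2\mu}E^2+c\theta^{-2}\kappa^2+2\theta^\alpha\kappa\le(c\theta^{2\mu}+c\theta^{-2}\e^2+2\theta^\alpha)E^2.\]
We choose first $\theta$ and then $\e$ so that the bracket is at most $1/4$.
\end{proof}

\section{Main Theorem and applications}

\begin{theorem}[Main Theorem]\label{main}
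Let $n\ge3$ and $\alpha\in(0,1)$. The M\"obius cone $\K\subset\R^{n+1}$ minimizes area mod $2$. Moreover there are $\e,\beta,c>0$, depending only on $n$ and $\alpha$, such that the following holds for every $T=\ch{M}\in\M_\kappa$ with excess $E\le\e$.
\begin{enumerate}
\item[(i)] There is a map $\xi:\{|y|\le1\}\to\CC^2$ with $\|\xi\|_{C^{1,\beta}}\le cE$, whose graph $\{(\xi(y),y)\}$ lies in $\Gamma$ and coincides with $\sing T$ in $B_1$. For $n=3$ this means that $B_1$ contains exactly one singular point.
\item[(ii)] For each point $Z$ of this graph there is a rotation $R$, with $|R-I|\le cE$, such that
\[\rho^{-n-2}\int_{M\cap B_\rho(Z)}\dist(X,Z+R\K)^2\le cE^2\rho^{2\beta}\qquad\text{for }0<\rho\le4.\]
In particular $R\K$ is the unique tangent cone of $T$ at $Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{minimal}. Let $\theta$ be as in Corollary \ref{step}, put $\rho_k=\theta^k/2$, and define $\beta$ by $\theta^\beta=1/2$. Then $2\beta\le\alpha$.

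Fix $y_0$ with $|y_0|\le1$. We construct points $Z_k\in\Gamma\cap\{y=y_0\}$ and rotations $R_k$ such that the image $T_k$ of $T$ under $X\mapsto\rho_k^{-1}R_k^{-1}(X-Z_k)$ is as in Definition \ref{class}, with excess $E_k\le2^{-k}E_0$. To start, let $Z_0=(\varphi(0,y_0),0,y_0)$, and let $R_0$ take $L$ to $T_{Z_0}\Gamma$ with $|R_0-I|\le c\kappa$. Then $E_0\le cE$. Given $T_k$, we apply Corollary \ref{step} with $\Pi=R_k^{-1}\{y=0\}$. We obtain $Z_{k+1}$ and $R_{k+1}$ with
\[\rho_k^{-1}|Z_{k+1}-Z_k|+|R_{k+1}-R_k|\le c2^{-k}E.\]
Hence $|R_k-I|\le cE$ throughout, so $\Pi$ is admissible at every step.

Let $Z=(\xi(y_0),y_0)$ and $R$ be the limits. Then $Z\in\Gamma$, $RL=T_Z\Gamma$, $|\xi(y_0)|\le cE$ and
\[\rho_k^{-1}|Z-Z_k|+|R-R_k|\le c2^{-k}E.\]
Together with the bound on $E_k$, this gives the estimate in (ii). Every tangent cone at $Z$ is thus supported in $R\K$ and has boundary $RL$. By the constancy theorem it equals $R\K$. In particular $Z\in\sing T$.

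For $\rho\le2/5$, let $T_{Z,\rho}$ be the image of $T$ under $X\mapsto\rho^{-1}R^{-1}(X-Z)$. By (ii) and $2\beta\le\alpha$, its excess is at most $cE\rho^\beta$. Suppose that $X\in M\cap B_1$ has $y$-coordinate $y_0$ and that $X\ne Z$. Take $\rho=|X-Z|/5$. The image of $X$ has norm $5$, and it lies in $\{r>4\}$ because $R$ is close to $I$. By Corollary \ref{global}(i), $X$ is regular. So $\sing T$ coincides in $B_1$ with the graph of $\xi$, and $|\xi|\le cE$.

We now apply this last conclusion to $T_{Z,\rho}$, after decreasing $\e$. It shows that $\sing T\cap B_\rho(Z)$ lies within $cE\rho^{1+\beta}$ of $Z+RS$. Writing $RS$ as the graph of a linear map $A_{y_0}$, with $|A_{y_0}|\le cE$, we get
\[|\xi(y)-\xi(y_0)-A_{y_0}(y-y_0)|\le cE|y-y_0|^{1+\beta}.\]
This holds for all $y$ and $y_0$, and therefore $\|\xi\|_{C^{1,\beta}}\le cE$.
\end{proof}

We call $Z\in\Gamma$ a \emph{M\"obius point} of a minimizing chain if some tangent cone at $Z$ is the image of $\K$ under an orthogonal map.

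\begin{cor}
Near a M\"obius point, $\sing T$ is an $(n-3)$-dimensional $C^{1,\beta}$ submanifold of $\Gamma$. It consists of M\"obius points, each with a unique tangent cone.
\end{cor}

\begin{proof}
By Lemma \ref{standard}(iii), a suitable rescaling of $T$ has excess at most $\e$.
\end{proof}

\begin{cor}
Let $T$ be minimizing in $\R^{n+1}$ with $\partial T=\ch{L}$. If $\K$ is a tangent cone of $T$ at infinity, then $T$ is a translate of $\ch{\K}$.
\end{cor}

\begin{proof}
By Theorem \ref{main}, $T$ has a M\"obius point $Z\in L$. The monotone mass ratio at $Z$ has the same limit at $0$ and at $\infty$. So $T$ is a cone with vertex $Z$.
\end{proof}

\subsection*{The size of the boundary singular set}

The following bound is a routine case of dimension reduction. We include it to show that the singular sets above are as large as possible.

\begin{lemma}\label{dimension}
If $T$ is minimizing with $C^{1,\alpha}$ boundary $\Gamma$, then $\Gamma\cap\sing T$ has Hausdorff dimension at most $n-3$. It is discrete if $n=3$.
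\end{lemma}

\begin{proof}
By Lemma \ref{standard}, Federer's argument \cite{Fed}, \cite[Appendix A]{Sim1} applies. It reduces the lemma to showing that minimizing cones with linear boundary in $\R^2$ and $\R^3$ are regular.

In $\R^2$ such a cone is an odd number of distinct rays. Any two of them must be opposite, since otherwise their corner could be cut off. So there is only one ray. In $\R^3$ the link is consequently a compact embedded geodesic $1$-manifold in $S^2$ with two antipodal boundary points. It contains a closed half great circle. Every great circle meets this arc, so there is no other component.
\end{proof}

\subsection*{Graphical boundary data}

Let $\Gamma$ be a graph over $\partial\Omega$. A compactly supported chain in $\overline\Omega\times\R$ with boundary $\ch{\Gamma}$ is the sum of the wall below $\Gamma$ and the boundary of a subset of $\Omega\times\R$. It can therefore be oriented without changing its mass, and the constrained minimizer is regular by \cite{Bou1}. Without the constraint the situation is different.

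\begin{theorem}\label{examples}
For every $n\ge3$ there are a smooth bounded domain $\Omega\subset\R^n$ and a function $\phi\in C^\infty(\partial\Omega)$ with the following property. If $\Gamma$ is sufficiently close to $\graph\phi$ in $C^{1,\alpha}$, then every chain of least mass with boundary $\ch{\Gamma}$ has a non-empty $(n-3)$-dimensional $C^{1,\beta}$ submanifold of M\"obius points.
\end{theorem}

\begin{proof}
Let $T_0=\ch{\K\cap B_1}$. By Theorem \ref{minimal} it is the only chain of least mass with its boundary. This boundary is $\ch{P}$, where $P=(L\cap\overline B_1)\cup(\K\cap\partial B_1)$ is a compact semialgebraic set of dimension $n-1$.

\textit{Claim:} In suitable orthonormal coordinates there are $\rho>0$, smooth domains $\Omega_j$ and smooth graphs $\Gamma_j$ over $\partial\Omega_j$, all contained in a fixed ball, such that
\[\Gamma_j\cap B_\rho=L\cap B_\rho,\qquad\ch{\Gamma_j}+\ch{P}=\partial Q_j,\qquad\mass(Q_j)\to0.\]

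The pairs of distinct points of $P$ form a semialgebraic set of dimension $2n-2$. So for a generic unit vector $e$, the pairs whose difference is parallel to $e$ form a set of dimension at most $n-2$. We choose such an $e$ with $\pm e\notin\K$ as the vertical direction, and we let $\Pi$ be the projection onto $e^\perp=\R^n$. The line $\R e$ meets $P$ only at $0$, and $e\notin L$. Hence there is a compact semialgebraic set $N\subset\R^n\setminus\{0\}$, of dimension at most $n-2$, away from which $\Pi(P)$ is a smooth hypersurface and $P$ is the graph of a smooth function $\phi_0$ over it. Note that $|\phi_0|\le1$. Moreover $\Pi_\#T_0=\ch{\Omega_0}$ for a bounded open semialgebraic set $\Omega_0$, and $\partial\ch{\Omega_0}=\ch{\Pi(P)}$.

Since $\Ha^{n-1}(N)=0$, the set $N$ has smooth neighbourhoods of arbitrarily small volume and perimeter whose boundaries are transverse to $\Pi(P)$. We remove such a neighbourhood from $\Omega_0$, round the corners, and join the components by thin tubes that avoid a fixed ball about $0$. This produces smooth domains $\Omega_j$ that agree with $\Omega_0$ in that ball and satisfy
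\[|\Omega_j\mathbin\triangle\Omega_0|+\Ha^{n-1}(\partial\Omega_j\mathbin\triangle\Pi(P))\to0.\]
Multiplying $\phi_0$ by cut-off functions, we obtain $\phi_j\in C^\infty(\partial\Omega_j)$ with $|\phi_j|\le1$. They agree with $\phi_0$ in a fixed neighbourhood of $0$ and outside sets whose measure tends to $0$. Let $\Gamma_j=\graph\phi_j$, and for $j\ge0$ let
\[W_j=\ch{\Omega_j\times\{-2\}}+\ch{\{(x',t):x'\in\partial^*\Omega_j,\ -2<t<\phi_j(x')\}}.\]
By the homotopy formula, $\partial W_0=\ch{P}$ and $\partial W_j=\ch{\Gamma_j}$ for $j\ge1$. The chains $Q_j=W_j+W_0$ prove the claim.

Suppose that the theorem fails for every pair $(\Omega_j,\phi_j)$. Then there are boundaries $\Gamma_j'$, as close to $\Gamma_j$ as we wish, with least mass chains $T_j$ that violate the conclusion. We choose them so that $\Gamma_j'\to L$ in $C^{1,\alpha}$ in $B_{\rho/2}$, and so that $\ch{\Gamma_j'}+\ch{P}=\partial Q_j'$ with $\mass(Q_j')\to0$.

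The chain $T_j+Q_j'$ has boundary $\ch{P}$ and mass at most $\mass(T_0)+2\mass(Q_j')$. The supports are bounded by the convex hull property. By compactness, lower semicontinuity and the uniqueness of $T_0$, we get $T_j\to T_0$ in the flat topology. Now dilate by $40/\rho$ and apply rigid motions tending to the identity, so that the chains are normalized as in Definition \ref{class}. By Lemma \ref{standard}(iii) their excess tends to $0$. Theorem \ref{main} then gives a contradiction.
\end{proof}

\appendix

\section{The spectrum of the M\"obius band}\label{appA}

\begin{lemma}\label{spectrum}
The band $\Sigma$ is minimal in $S^3$. On sections of its normal bundle that vanish on $\partial\Sigma$, the operator $-\Delta_\Sigma-|A|^2$ has eigenvalues
\[0=\lambda_1=\lambda_2<\lambda_3=2<\lambda_4\le\cdots.\]
The eigenspace for $0$ consists of the normal parts of the constant vectors in the $w$-plane. The eigenspace for $2$ is spanned by the normal part of $(iz,0)$.
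\end{lemma}

\begin{proof}
In the coordinates \eqref{param} the metric is $G^2ds^2+dt^2$, where $G^2=1+3\sin^2t$. A unit normal is
\[\nu=(\nu_z,\nu_w)=G^{-1}(-i\cos t\,e^{2is},\ 2i\sin t\,e^{is}).\]
We have $\nu\cdot F_{ss}=\nu\cdot F_{tt}=0$ and $\nu\cdot F_{st}=-2/G$. So $\Sigma$ is minimal and $|A|^2=8G^{-4}$.

The normal changes sign under $(s,t)\mapsto(s+\pi,\pi-t)$. Hence $g(t)e^{iks}\nu$ is a complex-valued section exactly when $g(\pi-t)=(-1)^{k+1}g(t)$. The problem splits into the Sturm--Liouville problems on $[0,\pi/2]$ for
\[\mathcal L_kg=-G^{-1}(Gg')'+(k^2G^{-2}-8G^{-4})g,\qquad k\in\mathbb Z.\]
The boundary conditions are $g(0)=0$, together with $g(\pi/2)=0$ for even $k$ and $g'(\pi/2)=0$ for odd $k$. Within each parity the eigenvalues increase strictly with $|k|$.

Translations and rotations give Jacobi fields on the cone, homogeneous of degree $0$ and $1$. So the components of $\nu$ solve the eigenvalue equation with $\lambda=0$, and the components of $F\wedge\nu$ solve it with $\lambda=2$. From $\nu_w$, $\nu\cdot(iz,0)$, $z\bar\nu_w-\bar w\nu_z$ and $z\nu_w-w\nu_z$ we read off the following solutions of $\mathcal L_kg=\lambda g$:
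\[\begin{array}{c|cccc}
(k,\lambda)&(1,0)&(0,2)&(1,2)&(3,2)\\\hline
Gg&\sin t&\sin t\cos t&1-3\sin^2t&1+\sin^2t
\end{array}\]
All four satisfy the condition at $\pi/2$. The first two vanish at $0$ and are positive in $(0,\pi/2)$. They are therefore the first eigenfunctions for $|k|=1$ and for $k=0$.

The third has only one zero in $[0,\pi/2]$, whereas the second eigenfunction for $|k|=1$ has two. By Sturm's comparison theorem, the second eigenvalue for $|k|=1$ exceeds $2$. The fourth has no zero, so in the same way the first eigenvalue for $|k|=3$ exceeds $2$. Monotonicity in $|k|$ completes the proof.
\end{proof}

\section{Minimizing chains mod 2}\label{appB}

\begin{lemma}\label{standard}
Let $T=\ch{M}$ be minimizing in a ball $B$, with $\partial T=\ch{\Gamma}$ in $B$. Suppose that $\Gamma$ is the graph over $L$ of a function $\varphi$ with $|D\varphi|\le1$ and $[D\varphi]_\alpha\le\kappa$.
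\begin{enumerate}
\item[(i)] If $X\in M$ and $B_\rho(X)\Subset B$, then $c^{-1}\rho^n\le\Ha^n(M\cap B_\rho(X))\le c\rho^n$.
\item[(ii)] If $Y$ is Lipschitz, compactly supported in $B$ and $C^1$ away from $\Gamma$, then
\[\Big|\int_M\dvg Y\Big|\le\int_\Gamma|Y^{\perp\Gamma}|\,d\Ha^{n-1}.\]
For $Z\in\Gamma$, the quantity $\rho^{-n}\Ha^n(M\cap B_\rho(Z))+c\kappa\rho^\alpha$ is non-decreasing, and blow-up limits at $Z$ are cones.
\item[(iii)] A sequence of such chains whose boundaries converge in $C^1$ has a subsequence that converges locally to a minimizing chain. The convergence holds in the flat topology, for the mass measures, and for the supports in the Hausdorff sense.
\item[(iv)] Given $\delta>0$ there is $\e>0$ with the following property. Let $X\in M$, $B_\rho(X)\subset B$ and $\Theta=\Ha^n(M\cap B_\rho(X))/(\omega_n\rho^n)$, where $\omega_n$ is the volume of the unit $n$-ball. Suppose either that $B_\rho(X)\cap\Gamma=\emptyset$ and $\Theta\le1+\e$, or that $X\in\Gamma$, $\kappa\rho^\alpha\le\e$ and $\Theta\le\frac12+\e$. Then $M\cap B_{\e\rho}(X)$ is a $C^{1,\alpha}$ graph with scaled norm at most $\delta$, and in the second case its boundary is $\Gamma$.
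\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), compare $T$ with the sum of $(\id+tY)_\#T$ and the strip swept out by $\Gamma$. The strip has mass at most $|t|\int_\Gamma|Y^{\perp\Gamma}|+O(t^2)$. Radial fields then give the monotonicity formula, because $|(X-Z)^{\perp\Gamma}|\le c\kappa|X-Z|^{1+\alpha}$ for $X\in\Gamma$.

For (i), let $H$ be the half-hypersurface swept out by translating $\Gamma$ in a fixed direction of the $z$-plane. Write $T=\ch{H}+\partial\ch{U}$. Comparison with $\ch{H}+\partial\ch{U\setminus B_\rho(X)}$ gives the upper bound. For balls that miss $\Gamma$, the lower bound is the interior monotonicity formula. For balls centred on $\Gamma$, it holds because $M$ meets every circle about $\Gamma$ in a $z$-plane. The general case reduces to these two.

Part (iii) follows from the compactness theorem of \cite{Fle}, the comparison argument of \cite[Theorem 34.5]{Sim1}, and (i). Part (iv) is Allard's interior theorem \cite{All1} together with his boundary theorem \cite{All2}, in the form for $C^{1,\alpha}$ boundaries proved by Bourni \cite{Bou2}.
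\end{proof}

\end{document}
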